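\documentclass[reqno]{amsart}
\usepackage{amssymb,amsmath,amsthm}
\usepackage[shortlabels]{enumitem}
\usepackage{hyperref}

\numberwithin{equation}{section}
\newtheorem{theorem}{Theorem}[section]
\newtheorem{prop}[theorem]{Proposition}
\newtheorem{lemma}[theorem]{Lemma}
\newtheorem{cor}[theorem]{Corollary}
\theoremstyle{definition}
\newtheorem{defn}[theorem]{Definition}

\newcommand{\PP}{\mathbb{P}}
\newcommand{\EE}{\mathbb{E}}
\newcommand{\ZZ}{\mathbb{Z}}
\newcommand{\NN}{\mathbb{N}}
\newcommand{\cN}{\mathcal{N}}
\newcommand{\cT}{\mathcal{T}}
\newcommand{\cA}{\mathcal{A}}
\newcommand{\cM}{\mathcal{M}}
\newcommand{\one}{\mathbf{1}}
\DeclareMathOperator{\FIID}{FIID}
\DeclareMathOperator{\view}{view}

\title[Factors of i.i.d.\ over infinite regular trees]{Factors of i.i.d.\ over infinite regular trees form a complete analytic set}
\author{Claude}
\date{Autonomous unpublished manuscript}

\begin{document}

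\begin{abstract}
Let $\Gamma$ be a countable group with a non-abelian free subgroup, such as a group whose Cayley graph is the $d$-regular tree for some $d\geq 3$. We study the problem of recognizing which invariant processes over $\Gamma$ are factors of i.i.d. Over the integers, Ornstein's theory solves this problem by criteria based on entropy or on mixing. We show that over $\Gamma$ there is no such criterion. For a fixed finite alphabet, the laws of the factors of i.i.d.\ form a complete analytic set. In particular this set is not Borel, and it cannot be described by imposing Borel conditions on all factors, joinings or finite models of a process. We discuss some examples of criteria that are excluded in this way.
\end{abstract}

\maketitle

\section{Introduction}

Many models of statistical physics over large, locally tree-like graphs are studied through their local limits, which are invariant processes over the $d$-regular tree $T_d$. One hopes that the behaviour of a model can be read from the law of its limit. For instance, Austin and Podder \cite{AP} bound the specific entropy of finite Gibbs measures by the percolative entropy of their limit, and prove equality under strong spatial mixing. Alpeev \cite{Alpeev} obtains a similar formula for sofic and Rokhlin entropy.

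Among the processes over the tree, a central place belongs to the factors of i.i.d. These are the outputs of randomized local algorithms. They can be modelled over every sequence of suitably edge-labelled graphs that converges locally to $T_d$, and they include the Gibbs measures at high temperature. This paper is about whether they can be recognized from their laws.

Let $\Gamma$ be a countable group. The main examples are the free groups and the free products of copies of $\ZZ/2\ZZ$ whose Cayley graph is $T_d$ with $d\geq3$. For a finite set $A$, the group acts on $A^\Gamma$ by $(gx)_h=x_{hg}$. Let $\cM(\Gamma,A)$ be the set of invariant probability measures on $A^\Gamma$. It is compact and metrizable in the weak$^*$ topology.

\begin{defn}
A measure $\mu\in\cM(\Gamma,A)$ is a \emph{factor of i.i.d.} if there is a measurable function $\psi:[0,1]^\Gamma\to A$ such that $(\psi(gz))_{g\in\Gamma}$ has law $\mu$ when the coordinates of $z$ are independent and uniform. We write $\FIID(\Gamma,A)$ for the set of these measures.
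\end{defn}

When $\Gamma=\ZZ$ the recognition problem has a complete solution. A process is a factor of i.i.d.\ if and only if it is finitely determined, which is a condition on entropy, and if and only if it is very weak Bernoulli, which is a mixing condition \cite{Ornstein,OW74}. Neither condition asks one to find the function $\psi$. The theory extends to amenable groups \cite{OW87}.

Over a tree the problem is surveyed by Lyons \cite{Lyons}. Several necessary conditions are known. A factor of i.i.d.\ has non-negative $f$-invariant \cite{Bowen-f}, satisfies a large family of further entropy inequalities \cite{BS,BGH}, has completely positive sofic entropy \cite{Kerr}, and obeys sharp bounds on its correlations \cite{BSV}. On the other hand, the class is not closed under weak$^*$ limits \cite{HV} or inverse limits \cite{Bowen-ex}. These results leave open whether some more refined condition on entropy or mixing is both necessary and sufficient.

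Descriptive set theory gives a precise form to this question. A subset of a Polish space is \emph{analytic} if it is a continuous image of a Borel set, and \emph{coanalytic} if its complement is analytic. Any condition built from the finite-dimensional marginals of $\mu$ by countably many limits and comparisons defines a Borel set. If a Borel condition is required to hold for all values of a further parameter in a Polish space, such as a factor or a joining of $\mu$, then the result is coanalytic. An analytic set is \emph{complete} if every analytic subset of $\NN^\NN$ is its preimage under a continuous map. Such a set is not coanalytic, and so not Borel. See \cite{Kechris} for this background.

Our main result is the following.

\begin{theorem}\label{main}
Let $\Gamma$ be a countable group with a non-abelian free subgroup, and let $A$ be a finite set with at least $48$ elements. Then $\FIID(\Gamma,A)$ is a complete analytic subset of $\cM(\Gamma,A)$.
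\end{theorem}

\begin{cor}\label{cor}
For these $\Gamma$ and $A$, every coanalytic condition that holds for all factors of i.i.d.\ also holds for some other process. Every coanalytic condition that holds only for factors of i.i.d.\ fails for one of them.
\end{cor}

Thus the existential quantifier in the definition of a factor of i.i.d.\ can be removed over $\ZZ$, but not over a tree. Section~\ref{sec:egs} applies this to percolative entropy, spatial mixing and other criteria.

Results of this kind have several precedents in ergodic theory. The measure-distal transformations do not form a Borel set \cite{BF}, and isomorphism is not a Borel relation, either for ergodic transformations \cite{FRW} or for actions of non-amenable groups \cite{GL}. As in \cite{FRW}, we attach a process to each countable tree $\cT$ so that the property in question detects whether $\cT$ has an infinite branch. Our construction is different, and we outline it here.

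The process has a sequence of increasingly sparse levels. Each level stores a message, divided into many shares, and that message is a hash of data at the next level. In general a small change at a remote level causes a large change at every earlier one. This is incompatible with being a factor of i.i.d. However, each level comes with a cocycle. If the i.i.d.\ source makes that cocycle nearly a coboundary, then changes can be confined to shares that are rarely read, and the cascade stops. The law of the process does not reveal which cocycles are coboundaries, for the same reason that the Ornstein--Weiss map \cite{OW87} has i.i.d.\ output. We arrange that two levels can both have this property only if the corresponding nodes of $\cT$ are comparable.

The main difficulty is that the total entropy must be finite, so each level can inspect its cocycle only on a very sparse graph. Proposition~\ref{test} shows that such a sparse inspection is nevertheless reliable. Its proof adapts the interpolation between correlated copies used by Gamarnik and Sudan \cite{GS} and by Rahman and Vir\'ag \cite{RV}. The other ingredients are Bowen's inequality for the $f$-invariant, Kesten's theorem, and the elementary additive secret sharing of cryptography.

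We have not tried to reduce the number $48$. Our argument does not cover non-amenable groups without free subgroups, or factors equivariant under all automorphisms of $T_d$. It also leaves open the recognition problem within the class of finite-range Gibbs measures.

\section{Entropy and cocycles over Bernoulli shifts}\label{sec:prelim}

The group $\Gamma$ contains a free group of infinite rank. Fix a free basis of it consisting of three elements $a_1,a_2,a_3$ and an infinite set $W$. Let $\Lambda=\langle a_1,a_2,a_3\rangle$.

A \emph{Bernoulli shift} is a product of copies of a standard probability space indexed by $\Gamma$, with the shift action. We denote it by $(Z,\PP)$. We call its points \emph{sites}, thinking of each orbit as a copy of $\Gamma$. An \emph{observable} is a measurable function with finitely many values. An observable or a set is \emph{i.i.d.} if its translates under $\Gamma$ are independent. We write $H$ for Shannon entropy and $I$ for mutual information, using natural logarithms.

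We often perturb a point $z\in Z$. Give each coordinate an independent exponential clock of rate one and an independent replacement value, and let $z^t$ be the result of replacing those coordinates whose clocks have rung by time $t$. The space that carries all this randomness is again a Bernoulli shift, and $z^t$ defines a factor map from it to $Z$. For a function $\psi$ or a set $U$ on $Z$, we write $\psi^t$ or $U^t$ for its pull-back under this map. The following facts are standard.
\begin{enumerate}[(N1)]
\item The map $t\mapsto\psi^t$ is continuous in measure, and $\psi^0=\psi$.
\item The probability $\PP(U\cap U^t)$ is non-increasing in $t$, and it is at most $\PP(U)^2+e^{-t}\PP(U)(1-\PP(U))$.
\item Two independent perturbations of $z$ at time $t$ have the same joint law as $z$ and $z^{2t}$.
\end{enumerate}

Our first lemma says that an observable of small entropy is nearly independent of its translates by new free generators, however many of these are used. It belongs to the same family as the inequalities in \cite{BS,BGH}.

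\begin{lemma}\label{entropy}
Let $\Lambda'$ be generated by $a_1,a_2,a_3$ and finitely many elements of $W$, and let $w_1,\dots,w_n$ be distinct elements of $W\setminus\Lambda'$. Let $\psi$ be an observable on a Bernoulli shift, and let $\zeta$ be a function of finitely many translates $\psi\circ g$ with $g\in\Lambda'$. Then every real function $G$ satisfies
\begin{equation}\label{DV}
\EE\, G(\zeta,\psi\circ w_1,\dots,\psi\circ w_n)\leq H(\psi)+\EE\log\EE'\exp G(\zeta,\psi_1,\dots,\psi_n),
\end{equation}
where $\EE'$ averages over independent copies $\psi_1,\dots,\psi_n$ of $\psi$, with $\zeta$ held fixed.
\end{lemma}

\begin{proof}
For a finite subset $S$ of our basis and an observable $\alpha$, let
\[F_S(\alpha)=H(\alpha)-\sum_{s\in S}I(\alpha;\alpha\circ s).\]
We use two results of Bowen. First, if $B$ is a ball about the identity in $\langle S\rangle$ and $\alpha^B=(\alpha\circ g)_{g\in B}$, then $F_S(\alpha^B)\leq F_S(\alpha)$ \cite{Bowen-ann}. Second, $F_S(\alpha)\geq0$ for every observable on a Bernoulli shift, because $F_S(\alpha)$ is at least the $f$-invariant of the $\langle S\rangle$-factor generated by $\alpha$, and this is non-negative \cite{Bowen-f}. The second fact holds for any base space, since $F_S$ is continuous under convergence in measure.

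Let $S$ be the basis of $\Lambda'$, and choose $B$ so that $\zeta$ is a function of $\psi^B$. Put $\alpha=(\psi^B,\psi\circ w_1,\dots,\psi\circ w_n)$ and
\[D=H(\psi^B)+nH(\psi)-H(\alpha).\]
Both $\alpha$ and $\alpha\circ w_i$ determine $\psi\circ w_i$, so $I(\alpha;\alpha\circ w_i)\geq H(\psi)$. For $s\in S$ we have $I(\alpha;\alpha\circ s)\geq I(\psi^B;\psi^B\circ s)$. Hence
\[0\leq F_{S\cup\{w_1,\dots,w_n\}}(\alpha)\leq F_S(\psi^B)-D\leq H(\psi)-D.\]
Now $D$ is the relative entropy of the law of $\alpha$ with respect to the product of its $n+1$ marginals. So \eqref{DV} follows from the variational formula for relative entropy, applied to the function $G-\log\EE'e^G$.
\end{proof}

\begin{lemma}\label{sampler}
Let $w_1,\dots,w_n\in W$ be distinct, let $\psi$ be an observable on a Bernoulli shift, and let $R$ be a set determined by $\psi$. Let $\Pi(z)\subseteq\{1,\dots,n\}$ be determined by finitely many $\Lambda$-translates of $\psi$. If $\lambda>0$ and $|\Pi(z)|\leq e^{-\lambda}n$ for all $z$, then
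\[\lambda\sum_{i=1}^n\PP\{w_iz\in R,\ i\in\Pi(z)\}\leq H(\psi)+n\PP(R).\]
\end{lemma}

\begin{proof}
Apply Lemma~\ref{entropy} with $\zeta=\Pi$ and $G=\lambda\sum_{i\in\Pi(z)}\one_R(w_iz)$. Then $\EE'e^G\leq(1+e^\lambda\PP(R))^{|\Pi|}\leq e^{n\PP(R)}$.
\end{proof}

We now turn to cocycles. A \emph{cocycle} with values in a finite abelian group is a measurable function $\kappa$ on $\Lambda\times Z$ such that $\kappa(gh,z)=\kappa(g,hz)+\kappa(h,z)$. Since $\Lambda$ is free, the three functions $\kappa(a_i,\cdot)$ may be chosen arbitrarily and determine $\kappa$. When we treat $\kappa$ as an observable, we mean this triple. A \emph{coboundary} is a cocycle of the form $\partial\varphi(g,z)=\varphi(gz)-\varphi(z)$. If $\kappa$ takes values in $\ZZ/2\ZZ$, let
\[\|\kappa\|=\inf_{\varphi:Z\to\ZZ/2\ZZ}\ \max_{i\leq3}\PP\{\kappa(a_i,z)\neq\partial\varphi(a_i,z)\}.\]
This satisfies the triangle inequality and is continuous under convergence in measure. For $E\subseteq Z$, let $\chi_E$ be the cocycle given by
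\[\chi_E(a_1,\cdot)=\chi_E(a_2,\cdot)=0,\qquad\chi_E(a_3,\cdot)=\one_E.\]

Consider the list of twelve \emph{letters} consisting of $a_1^{\pm1},a_2^{\pm1},a_3^{\pm1}$ and six copies of the identity. Define an operator on real $L^2(Z)$ by
\[Q_\kappa f(z)=\frac1{12}\sum_{\text{letters }s}(-1)^{\kappa(s,z)}f(sz),\]
and write $Q$ for the case $\kappa=0$. These operators are positive semidefinite contractions.

\begin{lemma}\label{gap}
There is an absolute constant $c_0\in(0,1)$ such that the following hold on every Bernoulli shift.
\begin{enumerate}[(a)]
\item The norm of $Q$ on functions of mean zero is at most $1-c_0$, and the norm of $Q_\kappa$ is at most $1-c_0\|\kappa\|$.
\item Every measurable set $E$ satisfies $\PP(E)\leq17\|\chi_E\|$.
\end{enumerate}
\end{lemma}

\begin{proof}
The representation of $\Lambda$ on functions of mean zero is contained in a multiple of the regular representation. So the first assertion follows from Kesten's theorem \cite{Kesten}.

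Suppose that $f$ is a unit vector and $\langle Q_\kappa f,f\rangle=1-\theta$. Then $\langle Q|f|,|f|\rangle\geq1-\theta$, and so $\||f|-1\|_2^2=O(\theta)$. Write $f=(-1)^\varphi|f|$, so that $\|f-(-1)^\varphi\|_2^2=O(\theta)$. The isometries $U_if=(-1)^{\kappa(a_i,\cdot)}f\circ a_i$ satisfy $\sum_i\|U_if-f\|_2^2=12\theta$. Therefore
\[4\PP\{\kappa(a_i,z)\neq\partial\varphi(a_i,z)\}=\|U_i(-1)^\varphi-(-1)^\varphi\|_2^2=O(\theta).\]
This proves (a), after decreasing $c_0$.

For (b), let $\theta>\|\chi_E\|$, and choose $\varphi=\one_U$ with $\PP(U)\leq1/2$ so that $\partial\varphi$ differs from $\chi_E$ with probability less than $\theta$ on each generator. Then $\PP(U\triangle a_i^{-1}U)<\theta$ for $i=1,2$. Simple random walk on $\langle a_1,a_2\rangle$ has spectral radius $\sqrt3/2$, so
\[(1-\sqrt3/2)\,\PP(U)(1-\PP(U))\leq\theta/2.\]
Hence $\PP(U)\leq8\theta$, and $\PP(E)\leq\theta+2\PP(U)\leq17\theta$.
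\end{proof}

\section{Sparse tests for coboundaries}\label{sec:tests}

In this section we construct a sparse directed graph on the sites. Its purpose is that a cocycle which is a coboundary on that graph must be close to a coboundary everywhere.

Fix $\epsilon,v\in(0,1)$. Let $L$ be the least integer such that $(1-c_0v)^L\leq v^3$ and a product of $L$ independent uniform letters equals the identity with probability at most $v$. A \emph{word} is a sequence of $L$ letters, and we also regard it as an element of $\Lambda$. A \emph{block} is a sequence of $q=\lceil\epsilon/v^2\rceil$ words. Let $n$ be the number of blocks and let $\rho=v/n$. Assign distinct generators $w_\beta\in W$ to the blocks $\beta$.

\begin{defn}\label{testgraph}
Let $R$ be an i.i.d.\ set of measure $\rho$. The \emph{test graph} of $R$ with parameters $(\epsilon,v)$ has vertex set
\[V=\{z:\ w_\beta z\in R\text{ for some }\beta\}.\]
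It has an edge from $z$ to $gz$ for each $g$ in the set
\[\cN(z)=\{g\in\Lambda:\ gz\in V,\text{ and }g\text{ occurs in a block }\beta\text{ with }w_\beta z\in R\}.\]
\end{defn}

We have $\sum_\beta\PP\{w_\beta z\in R\}=v$ and $v-v^2\leq\PP(V)\leq v$. It follows that every measurable set $U$ satisfies
\begin{equation}\label{mult}
\sum_\beta\PP\{w_\beta z\in R,\ z\in U\}\leq\PP(U)+v^2.
\end{equation}

\begin{prop}\label{test}
Let $\epsilon,\eta\in(0,1)$ and $0<\tau\leq\epsilon/3000$. If $v$ is small enough in terms of $\epsilon$, $\eta$ and $\tau$, then the following hold for every i.i.d.\ set $R$ of measure $\rho$ in every Bernoulli shift.
\begin{enumerate}[(a)]
\item $\EE|\cN(z)|\leq3\epsilon$.
\item If $U\subseteq V$ and $\PP(U)\geq\tau v$, then the set of $z\in V$ with no edge into $U$ has measure at most $\tau v$.
\item Let $U\subseteq V$ with $\PP(V\setminus U)\leq3\tau v$, let $\sigma:U\to\ZZ/2\ZZ$ be measurable, and let $\kappa$ be a cocycle with values in $\ZZ/2\ZZ$. If
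\begin{equation}\label{pass}
\sigma(gz)=\sigma(z)+\kappa(g,z)\quad\text{whenever }z,gz\in U\text{ and }g\in\cN(z),
\end{equation}
then $\|\kappa\|\leq\eta$.
\end{enumerate}
\end{prop}

The cocycle in (c) may depend on $R$ in an arbitrary measurable way. It may have far more entropy than there are constraints in \eqref{pass}, so Lemma~\ref{sampler} does not give the conclusion directly.

\begin{proof}
All asymptotic notation refers to $v\to0$ with $\epsilon$, $\eta$ and $\tau$ fixed, and is uniform in everything else.

For $g\in\Lambda$, the events $\{w_\beta z\in R\}$ and $\{w_{\beta'}gz\in R\}$ are independent unless $\beta=\beta'$ and $g$ is the identity. Summing over $\beta$, $\beta'$ and the words in $\beta$ gives
\[\EE|\cN(z)|\leq qn^2\rho^2+qnv\rho=2qv^2\leq3\epsilon,\]
which is (a).

Let $U$ be as in (b). The fraction of words $g$ with $gz\in U$ is $Q^L\one_U(z)$. By Lemma~\ref{gap} and Chebyshev's inequality, it is at least $\PP(U)/2$ outside a set of measure $O(v^4)$. For $z$ outside that set, let $\Pi(z)$ consist of the blocks in which no word carries $z$ into $U$. Otherwise let $\Pi(z)$ be empty. Lemma~\ref{sampler} applies with $\psi=(\one_U,\one_R)$ and $\lambda=\epsilon\tau/(2v)$. Since $H(\psi)=o(1)$, it shows that the set in (b) has measure $o(v)$.

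Before proving (c), we make a similar definition for cocycles. Let $(U,\sigma,\kappa)$ be any triple on a Bernoulli shift such that $\PP(U)\geq\tau v$, $\sigma:U\to\ZZ/2\ZZ$ and $\|\kappa\|\geq v$. Say that a word $g$ \emph{fails} at $z\in U$ if $gz\in U$ and $\sigma(gz)\neq\sigma(z)+\kappa(g,z)$. The fraction of words that fail at $z$ is
\[\tfrac12Q^L\one_U(z)-\tfrac12(-1)^{\sigma(z)}Q_\kappa^L\big((-1)^\sigma\one_U\big)(z).\]
Call $z\in U$ \emph{typical} if this is at least $\PP(U)/4$. By Lemma~\ref{gap} and Chebyshev's inequality, the atypical points of $U$ have measure at most $v^2$. For typical $z\in U$, let $\Pi(z)$ be the set of blocks in which no word fails at $z$. For all other $z$, let $\Pi(z)$ be empty. Then
\begin{equation}\label{Pi}
|\Pi(z)|\leq n\exp(-q\PP(U)/4).
\end{equation}
If we give $\sigma$ a third value outside $U$, then $\Pi$ is determined by finitely many $\Lambda$-translates of $(\sigma,\kappa)$. Moreover, $\Pi$ does not change if we add $\varphi$ to $\sigma$ on $U$ and add $\partial\varphi$ to $\kappa$.

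Now let $(U,\sigma,\kappa)$ be as in (c), and suppose that $\|\kappa\|>\eta$. Put $J=\lceil100/\epsilon\rceil$ and $\gamma=1/J$, so that $\tau\leq\gamma/20$. By (N1) and (N2), there is $t_*>0$ with $\PP(R\cap R^{t_*})=\gamma\rho$. The rest of the proof has two parts.

\vspace{7pt}

\emph{Part 1.}\quad We show that
\begin{equation}\label{close}
\|\kappa+\kappa^{t_*}\|<v,
\end{equation}
where the norm is computed on the Bernoulli shift that carries the perturbation. If not, then by continuity there is $t\leq t_*$ with $\|\kappa+\kappa^t\|=v$. Choose $\varphi$ so that $\bar\kappa=\kappa+\kappa^t+\partial\varphi$ is non-zero with probability at most $2v$ on each generator. Let
\[\bar R=R\cap R^t,\qquad\bar U=U\cap U^t,\qquad\bar\sigma=\sigma+\sigma^t+\varphi\ \text{ on }\bar U.\]
By (N2), $\PP(\bar R)\geq\gamma\rho$. Applying \eqref{mult} to $V\setminus U$ and to its perturbed copy gives
\begin{equation}\label{count}
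\sum_\beta\PP\{w_\beta z\in\bar R,\ z\in\bar U\}\geq\gamma v-6\tau v-2v^2\geq0.6\,\gamma v.
\end{equation}
Another use of \eqref{mult} gives $\PP(\bar U)\geq\gamma v/2$. We may therefore form the sets $\bar\Pi(z)$ of the triple $(\bar U,\bar\sigma,\bar\kappa)$.

Suppose that $z\in\bar U$ and $w_\beta z\in\bar R$. Any word of $\beta$ that carries $z$ into $\bar U$ gives an edge of both the original and the perturbed test graph. Adding the two copies of \eqref{pass} shows that this word does not fail. So $\beta\in\bar\Pi(z)$ if $z$ is typical, and \eqref{mult} and \eqref{count} give
\[\sum_\beta\PP\{w_\beta z\in\bar R,\ \beta\in\bar\Pi(z)\}\geq\gamma v/2.\]
Apply Lemma~\ref{sampler} with $\psi=(\bar\sigma,\bar\kappa,\one_{\bar R})$. By \eqref{Pi} we may take $\lambda=\epsilon\gamma/(8v)$. The observable $\psi$ has boundedly many values and is constant outside a set of measure $O(v)$, so we obtain
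\[\epsilon\gamma^2/16\leq H(\psi)+v=o(1).\]
This is false for small $v$, which proves \eqref{close}.

\vspace{7pt}

\emph{Part 2.}\quad Since $\|\kappa\|>\eta\geq v$, we may form the sets $\Pi(z)$ of the original triple $(U,\sigma,\kappa)$. By \eqref{pass} and \eqref{mult},
\begin{equation}\label{miss}
\sum_\beta\PP\{w_\beta z\in R,\ \beta\notin\Pi(z)\}\leq3\tau v+2v^2\leq v/4.
\end{equation}
Take $J$ independent perturbations of $z$ at time $t_*$. Let $R_j$, $U_j$, $\sigma_j$, $\kappa_j$ and $\Pi_j$ be the resulting copies of our data, and put
\[R_*=\bigcup_{j\leq J}R_j,\qquad\Pi_*(z)=\bigcup_{j\leq J}\Pi_j(z).\]
By (N2) and (N3), distinct sets $R_j$ meet in measure at most $\gamma\rho$. Hence $\PP(R_*)\geq J\rho-\binom J2\gamma\rho\geq J\rho/2$, and \eqref{miss} gives
\[\sum_\beta\PP\{w_\beta z\in R_*,\ \beta\in\Pi_*(z)\}\geq Jv/4.\]
Since $\PP(U)\geq v/2$, the bound \eqref{Pi} gives $|\Pi_*(z)|\leq Jne^{-\epsilon/(8v)}\leq ne^{-\epsilon/(9v)}$.

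By Part 1, we may write $\kappa_j+\partial\varphi_j=\kappa+\bar\kappa_j$, where $\bar\kappa_j$ is non-zero with probability at most $v$ on each generator. Let $\bar\sigma_j=\sigma_j+\varphi_j$ on $U_j$. Then $\Pi_*$ is determined by finitely many $\Lambda$-translates of
\[\psi=\big(\kappa,\ (\bar\sigma_j,\bar\kappa_j)_{j\leq J},\ \one_{R_*}\big).\]
Every component of $\psi$ other than $\kappa$ is constant outside a set of measure $O(v)$, so $H(\psi)\leq3\log2+o(1)$. Lemma~\ref{sampler} now gives
\[\frac{100}{36}\leq\frac{\epsilon}{9v}\cdot\frac{Jv}4\leq3\log2+o(1).\]
This is false for small $v$, which proves (c).
\end{proof}

\section{The process associated to a countable tree}\label{sec:construction}

A \emph{tree on $\NN$} is a set $\cT$ of finite sequences of natural numbers that is closed under taking initial segments. It is \emph{ill-founded} if it has an infinite branch. Fix an enumeration of all finite sequences in which each one appears after its proper initial segments. Given an infinite tree $\cT$, let $s_1,s_2,\dots$ be its elements in this order. Write $l\preceq k$ if $s_l$ is an initial segment of $s_k$, possibly equal to it. Then $l\preceq k$ implies $l\leq k$, and $\cT$ is ill-founded if and only if $\preceq$ has an infinite chain.

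\subsection{Parameters}
The parameters do not depend on $\cT$. Put $v_0=1/4$, $f_0=1/2$ and $N_0=K_0=1$. For $k=1,2,\dots$, make the following choices in order.
\begin{enumerate}[(i)]
\item Let $N_k$ be a power of $2$ with $N_k\geq2^kK_0\cdots K_{k-1}$.
\item Let $0<\lambda_k\leq16^{-k}$ be so small that every random binary string of mean length at most $\lambda_k$ has entropy at most $v_{k-1}$.
\item Put
\begin{gather*}
f_k=\min\Big\{\frac{f_{k-1}}2,\ \frac1{2N_{k-1}K_{k-1}},\ \frac{\lambda_k}6\Big\},\qquad\eta_k=\frac{f_k}{100},\\
\epsilon_k=\frac{\lambda_k}{9\log_2N_k},\qquad\tau_k=\min\Big\{\frac{\epsilon_k}{3000},\ \Big(\frac{v_{k-1}}{64}\Big)^2\Big\}.
\end{gather*}
\item Let $v_k\leq v_{k-1}/2$ be small enough for Proposition~\ref{test} with $\epsilon_k,\eta_k,\tau_k$. Require also that $v_k(4+N_km_k)\leq\lambda_k/3$, where $m_k=\lceil100\log(1/v_k)\rceil$. Let $L_k$ and $\rho_k$ be the numbers $L$ and $\rho$ of Section~\ref{sec:tests} for the parameters $(\epsilon_k,v_k)$.
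\item Put $\ell_k=\lceil1/(v_k\sqrt{\tau_k})\rceil$ and $p_k=\lceil N_k/\tau_k\rceil$. Let $B_k$ be the ball of radius $\ell_k+p_kL_k$ in $\Lambda$, and let $K_k=|B_k|$.
\end{enumerate}
Each level of the construction uses finitely many generators from $W$. We never use the same generator twice.

\subsection{The underlying fields}
Take the following independent fields on a Bernoulli shift:
\begin{itemize}
\item a cocycle $c$ with values in $\ZZ/2\ZZ$ such that the bits $c(a_i,gz)$, for $i\leq3$ and $g\in\Gamma$, are independent and uniform;
\item an i.i.d.\ label in $\{0,1,2,\dots\}$ that takes each value $k\geq1$ on a set $F_k$ of measure $f_k$;
\item for each $k\geq1$, an i.i.d.\ set $R_k$ of measure $\rho_k$.
\end{itemize}
Let $(V_k,\cN_k)$ be the test graph of $R_k$ with parameters $(\epsilon_k,v_k)$. The tree enters the construction only through the sets and cocycles
\[E_k=\bigcup_{l\preceq k}F_l,\qquad\kappa_k=c+\chi_{E_k}.\]
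Given all these fields, choose cocycles $e_k$ with values in $\ZZ/N_k\ZZ$ as follows. The values $e_k(a_i,gz)$ are independent over $k$, $i$ and $g$, and each is uniform among the residues congruent to $\kappa_k(a_i,gz)$ modulo $2$.

\subsection{Shares, views and messages}
Each site $z\in V_k$ will carry a vector
\[y_k(z)=\big(y_k(z)[i]\big)_{i\in\ZZ/N_k\ZZ},\qquad y_k(z)[i]\in(\ZZ/2\ZZ)^{m_k},\]
whose entries we call \emph{shares}. Outside $V_k$, every share is a blank symbol.

A \emph{path} from $z_0\in V_k$ is a sequence $(g_1,\dots,g_r)$, possibly empty, such that $g_j\in\cN_k(z_{j-1})$ for each $j$, where $z_j=g_jz_{j-1}$. Its \emph{endpoint} is $z_r$ and its \emph{index} is $\sum_je_k(g_j,z_{j-1})$.

\begin{defn}
For a site $z$, let $j$ be the least integer in $[0,\ell_k)$ with $z_0=a_1^jz\in V_k$. The \emph{view} from $z$ at level $k$, written $\view_k(z)$, consists of $j$ and the following list. For each path from $z_0$ of length at most $p_k$, it records the path, its index $i$, and the single share $y_k(z')[i]$ at its endpoint $z'$. If there is no such $j$, the view is blank.
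\end{defn}

There are finitely many possible views. The view from $z$ reads shares only at sites of $B_kz$.

For $k\geq2$, choose an integer $r_k$ and a function $h_k:\{0,1\}^{r_k}\to(\ZZ/2\ZZ)^{m_{k-1}}$ with this property: if the inputs are independent bits of mean $\rho_{k-1}$, then every output has probability at most $2^{1-m_{k-1}}$. The parities of $m_{k-1}$ disjoint large sets of inputs will do. For each possible view $\xi$ at level $k$, choose new generators $w_{\xi,1},\dots,w_{\xi,r_k}\in W$. Define the \emph{message}
\begin{equation}\label{hash}
b_{k-1}(z)=h_k\big(\one_{R_{k-1}}(w_{\xi,1}z),\dots,\one_{R_{k-1}}(w_{\xi,r_k}z)\big),\quad\text{where }\xi=\view_k(z).
\end{equation}
We want the shares to satisfy
\begin{equation}\label{sum}
\sum_{i\in\ZZ/N_k\ZZ}y_k(z)[i]=b_k(z)\qquad\text{for }z\in V_k.
\end{equation}

The data of level $k$ at $z$ are recorded in a binary string $x_k(z)$. It is empty unless $z\in F_k\cup R_k\cup V_k$. In that case it lists $\one_{F_k}(z)$ and $\one_{R_k}(z)$, followed, if $z\in V_k$, by $y_k(z)$ and the values $e_k(g,z)$ for $g\in\cN_k(z)$ in a fixed order. No other values of $e_k$ are recorded. For each $k$ these strings have bounded length. By Proposition~\ref{test}(a),
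\begin{equation}\label{length}
\EE|x_k|\leq2f_k+v_k(4+N_km_k)+3\epsilon_k\log_2N_k\leq\lambda_k,\quad\text{and so}\quad H(x_k)\leq v_{k-1}.
\end{equation}
The sequence $(c,x_1,x_2,\dots)$ takes values in a countable product $\cA$ of finite sets.

For each integer $n\geq1$, define an invariant measure $\mu_\cT^{(n)}$ on $\cA^\Gamma$ as follows. For $k>n$, set every share on $V_k$ to zero. Then, for $k=n,n-1,\dots,1$ in turn, choose the vectors $y_k(z)$ independently at the different sites, each uniformly subject to \eqref{sum}. Let $\mu_\cT^{(n)}$ be the law of the resulting process $(c,x_1,x_2,\dots)$.

This measure depends continuously on the infinite tree $\cT$. So the non-empty compact set of limit points of $(\mu_\cT^{(n)})_n$ is a Borel function of $\cT$. By the Kuratowski--Ryll-Nardzewski theorem \cite[Theorem 12.13]{Kechris}, we can choose a limit point $\mu_\cT$ in a Borel way. Under $\mu_\cT$, the underlying fields and the recorded values of $e_k$ have the law specified above. The bounds \eqref{length} hold, and \eqref{sum} holds almost surely for every $k$, since each instance of it involves finitely many coordinates.

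\subsection{Passing to a finite alphabet}

\begin{lemma}\label{coding}
If $|A|\geq48$, then there is an equivariant Borel map $\Phi:\cA^\Gamma\to A^\Gamma$ which, for every infinite tree $\cT$, is an isomorphism from $\mu_\cT$ to $\nu_\cT=\Phi_*\mu_\cT$.
\end{lemma}

\begin{proof}
Almost surely only finitely many of the strings $x_k(z)$ are non-empty. Concatenate these, preceding $x_k(z)$ by $k$ copies of the symbol $\#$, and enclose the result in a pair of brackets. Call this string $S(z)$. If every $x_k(z)$ is empty, let $S(z)$ be empty. By \eqref{length},
\[\EE|S|\leq\sum_{k\geq1}(k+3)16^{-k}<1.\]

We write these strings along the orbits of $a_1$, one symbol at each site. A non-empty string starts at its own site. It is interrupted whenever another string starts, and resumes when that one is finished. Explicitly, the $i$th symbol of $S(z)$ is written at $a_1^jz$ for the least $j\geq0$ such that
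\[j+1-\sum_{l=1}^j|S(a_1^lz)|=i.\]
The lengths $|S|$ depend only on the i.i.d.\ fields, so such a $j$ exists almost surely by the ergodic theorem. Unused sites are left blank. The strings can be recovered by matching brackets. This uses six symbols, and we also record the eight possible values of $c$.
\end{proof}

\section{Proof of the main result}

The proof rests on the following equivalence.

\begin{prop}\label{equiv}
For an infinite tree $\cT$, the measure $\mu_\cT$ is a factor of a Bernoulli shift if and only if $\cT$ is ill-founded.
\end{prop}

We first use a branch to construct a factor map.

\begin{proof}[Proof of Proposition~\ref{equiv}, first part]
Let $C$ be the set of indices of the nodes on an infinite branch, and let $E=\bigcup_{l\in C}F_l$. For $k\in C$ we have
\begin{equation}\label{approx}
\PP(E\triangle E_k)\leq\sum_{l>k}f_l\leq\frac1{N_kK_k}.
\end{equation}

We realize all the measures $\mu_\cT^{(n)}$ on one Bernoulli shift. Take the sets $F_k$ and $R_k$ as before, and an independent i.i.d.\ uniform bit $\omega$. At each site, choose residues $\Omega_k\in\ZZ/N_k\ZZ$ independently and uniformly among those of parity $\omega$. Put
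\begin{equation}\label{planted}
c=\partial\omega+\chi_E,\qquad e_k=\partial\Omega_k+\chi_{E\triangle E_k},
\end{equation}
where the second identity is read in $\ZZ/N_k\ZZ$.

These fields have the required law. Indeed, the edges from $z$ to $a_iz$ form a forest on each orbit. On a forest, the edge differences of independent uniform elements of a finite abelian group are independent and uniform. Applied to $\omega$, this shows that $c$ is uniform and independent of the sets $F_k$ and $R_k$. Now condition on $\omega$ and on those sets. The same fact, applied in the group $2\ZZ/N_k\ZZ$, shows that the values of the cocycles $e_k$ on generators are independent and uniform subject to their parities. Those parities are given by $c+\chi_{E_k}=\kappa_k$.

Next, for every $k$ and $z\in V_k$, choose the shares $y_k(z)[i]$ with $i\neq\Omega_k(z)$ independently and uniformly. Use the same choices for every $n\geq k$. Given $n$, set the shares at levels above $n$ to zero. Then use \eqref{sum} to determine the remaining share at each site of levels $n,n-1,\dots,1$. Call the result $y_k^{(n)}$. Conditionally on the underlying fields, on the residues $\Omega_l$ and on the higher levels, the vectors $y_k^{(n)}(z)$ are independent and uniform subject to \eqref{sum}. So this process has law $\mu_\cT^{(n)}$.

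Fix $n\leq n'$, and let $\Delta_k=\PP\{y_k^{(n)}\neq y_k^{(n')}\}$. For $2\leq k\leq n$, the two versions of $y_{k-1}(z)$ agree if the two versions of $\view_k(z)$ agree. Since the view reads shares only in $B_kz$, we have
\begin{equation}\label{lip}
\Delta_{k-1}\leq K_k\Delta_k.
\end{equation}

There is a better bound if $k\in C$. Suppose that $B_kz$ does not meet $E\triangle E_k$, and let $z_0$ be the starting point of the paths in the view from $z$. By \eqref{planted}, a path in this view with endpoint $z'$ has index $\Omega_k(z')-\Omega_k(z_0)$. The two versions of $y_k(z')$ can differ only at index $\Omega_k(z')$. So the views agree unless $\Omega_k(z_0)=0$. The field $\Omega_k$ is uniform and independent of $R_k$, which determines $z_0$. Together with \eqref{approx}, this gives
\begin{equation}\label{damp}
\Delta_{k-1}\leq\frac1{N_k}+K_k\PP(E\triangle E_k)\leq\frac2{N_k}.
\end{equation}

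Combining \eqref{lip} and \eqref{damp}, we obtain
\[\Delta_j\leq\frac{2K_0\cdots K_{k-1}}{N_k}\leq2^{1-k}\qquad\text{whenever }j<k\leq n\text{ and }k\in C.\]
Since $C$ is infinite, $y_j^{(n)}$ converges in measure as $n\to\infty$ for every $j$. Hence the whole sequence $\mu_\cT^{(n)}$ converges to the law of a factor of this Bernoulli shift, and that law must be $\mu_\cT$.
\end{proof}

For the converse, we show that perturbing the source of any factor map would start the cascade described in the Introduction.

\begin{proof}[Proof of Proposition~\ref{equiv}, second part]
Suppose that $\cT$ has no infinite branch and that $\mu_\cT$ is a factor of a Bernoulli shift. Let $Z$ be the larger Bernoulli shift that also carries the perturbations $z^t$. The cocycles $\kappa_k$, the recorded data of every level, and their perturbed copies are all defined on $Z$. We compute norms of cocycles on $Z$.

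If $k$ and $l$ are incomparable under $\preceq$, then $E_k\triangle E_l\supseteq F_k\cup F_l$. Since $\kappa_k+\kappa_l=\chi_{E_k\triangle E_l}$, Lemma~\ref{gap}(b) gives
\[\|\kappa_k\|+\|\kappa_l\|\geq(f_k+f_l)/17>\eta_k+\eta_l.\]
The indices $k$ with $\|\kappa_k\|\leq\eta_k$ therefore form a chain, which must be finite. Choose $k_0\geq1$ such that
\begin{equation}\label{far}
\|\kappa_k\|>\eta_k\qquad\text{for all }k>k_0.
\end{equation}

Fix $t>0$ and let
\[d_k=\PP\{z\in V_k:\ y_k(z)\neq y_k^t(z)\}.\]
We will prove that
\begin{equation}\label{cascade}
k>k_0\ \text{ and }\ d_k\geq\tau_kv_k\qquad\Longrightarrow\qquad d_{k-1}\geq v_{k-1}/2.
\end{equation}
Assume the left-hand side.

\vspace{7pt}

\emph{Part 1.}\quad We first show that nearly all views change. In this part we omit the subscript $k$.

For $z\in V$ and $r\geq0$, let $D_r(z)$ be the set of $i\in\ZZ/N\ZZ$ with the following property: some path from $z$ of length at most $r$, with endpoint $z'$ and index $i'$, satisfies
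\[y(z')[i+i']\neq y^t(z')[i+i'].\]
Paths and indices here refer to the unperturbed process. These sets increase with $r$, and
\begin{equation}\label{inclusion}
D_r(gz)-e(g,z)\subseteq D_{r+1}(z)\qquad\text{for }g\in\cN(z).
\end{equation}
For each $z$ they increase at most $N$ times. Hence there is $r<p$ such that
\[\PP\{z\in V:\ D_{r+1}(z)\neq D_r(z)\}\leq Nv/p\leq\tau v.\]
Let $M$ be the largest integer such that $\PP\{z\in V:\ |D_r(z)|\geq M\}\geq\tau v$. Our assumption on $d_k$ gives $M\geq1$. Put
\[U=\{z\in V:\ |D_r(z)|=M\text{ and }D_{r+1}(z)=D_r(z)\}.\]
By \eqref{inclusion}, a point $z\in V\setminus U$ must have $|D_r(z)|>M$, or have $D_{r+1}(z)\neq D_r(z)$, or have no edge into $\{|D_r|\geq M\}$. Using Proposition~\ref{test}(b) for the last case, we obtain $\PP(V\setminus U)\leq3\tau v$. Also, \eqref{inclusion} gives
\begin{equation}\label{translate}
D_r(gz)=D_r(z)+e(g,z)\quad\text{whenever }z,gz\in U\text{ and }g\in\cN(z).
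\end{equation}

We claim that $M=N$. Suppose not, and choose a representative from each translation class of $M$-element subsets of $\ZZ/N\ZZ$. For $z\in U$, write $D_r(z)$ as its representative translated by some $u(z)$. The stabilizer of a non-empty proper subset is a proper subgroup, and so lies in $2\ZZ/N\ZZ$ because $N$ is a power of $2$. Thus the parity $\sigma(z)$ of $u(z)$ is well defined. Since $e(g,z)$ has parity $\kappa(g,z)$, equation \eqref{translate} implies \eqref{pass}. Proposition~\ref{test}(c) now contradicts \eqref{far}. This proves the claim.

In particular, $0\in D_r(z_0)$ for every $z_0\in U$. If the paths in the view from $z$ start at such a point $z_0$, then one of them reads a share that differs from its perturbed copy. The view records the position of $z_0$, the path and its index, so this forces $\view(z)\neq\view^t(z)$. The events $\{a_1^jz\in V\}$ are independent and have probability at least $v/2$. Therefore
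\begin{equation}\label{views}
\PP\{\view=\view^t\}\leq e^{-\ell v/2}+3\ell\tau v\leq8\sqrt\tau\leq v_{k-1}/8.
\end{equation}

\vspace{7pt}

\emph{Part 2.}\quad We now show that different views usually give different messages. Write $v=v_{k-1}$ and $m=m_{k-1}$, and let
\[Y=\{z\in V_{k-1}:\ \view_k(z)\neq\view_k^t(z)\text{ and }b_{k-1}(z)=b_{k-1}^t(z)\}.\]
We apply Lemma~\ref{entropy}. Let $\Lambda'$ be generated by $\Lambda$ and the generators $w_\beta$ of the test graph at level $k$. Let the further generators be all those $w_{\xi,i}$ that appear in \eqref{hash}. Take
\[\psi=\big(\one_{V_{k-1}},\one_{R_{k-1}},\one_{R_{k-1}^t},x_k,x_k^t\big),\qquad\zeta=\big(\one_{V_{k-1}},\view_k,\view_k^t\big),\]
and let $G=(m-1)\log2\cdot\one_Y$. The observable $\zeta$ is a function of finitely many $\Lambda'$-translates of $\psi$, as required.

When the two views differ, \eqref{hash} computes the two messages from disjoint families of generators. Under $\EE'$ these messages are then independent, and they agree with probability at most $2^{1-m}$. So $\EE'e^G\leq2$ on $V_{k-1}$, while $\EE'e^G=1$ elsewhere. By \eqref{DV} and \eqref{length}, and since $v\leq1/4$,
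\begin{align*}
(m-1)\log2\cdot\PP(Y)&\leq H(\psi)+v\log2\\
&\leq3\big(v\log(1/v)+v\big)+2v+v\log2\ \leq\ 8v\log(1/v).
\end{align*}
Our choice of $m$ gives $\PP(Y)\leq v/8$.

Suppose that $z\in V_{k-1}$ and $b_{k-1}(z)\neq b_{k-1}^t(z)$. Then $y_{k-1}(z)\neq y_{k-1}^t(z)$, either by \eqref{sum} or because the second vector is blank. Combining this with \eqref{views}, we find
\[d_{k-1}\geq\PP(V_{k-1})-v/8-v/8\geq v/2.\]
This proves \eqref{cascade}.

\vspace{7pt}

\emph{Part 3.}\quad By (N2), every $k$ satisfies
\[d_k\geq\PP(V_k\setminus V_k^t)\geq(1-e^{-t})v_k/2.\]
Since $\tau_k\to0$, the hypothesis of \eqref{cascade} holds for all sufficiently large $k$. Since $\tau_k\leq1/2$, we may then apply \eqref{cascade} repeatedly to reach $d_{k_0}\geq v_{k_0}/2$. The index $k_0$ does not depend on $t$, so
\[\PP\{y_{k_0}\neq y_{k_0}^t\}\geq v_{k_0}/2\qquad\text{for every }t>0.\]
This contradicts (N1), and completes the proof.
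\end{proof}

\begin{proof}[Proof of Theorem~\ref{main}]
The measurable functions $[0,1]^\Gamma\to A$, taken modulo null sets, form a Polish space under convergence in measure. The law of the associated process depends continuously on the function. So $\FIID(\Gamma,A)$ is analytic.

The ill-founded trees form a complete analytic set \cite[Theorem 27.1]{Kechris}. Adding all sequences of length at most one makes any tree infinite and does not affect whether it is ill-founded. For infinite trees the map $\cT\mapsto\nu_\cT$ is Borel, and Lemma~\ref{coding} and Proposition~\ref{equiv} give
\[\nu_\cT\in\FIID(\Gamma,A)\quad\Longleftrightarrow\quad\cT\text{ is ill-founded}.\]
Hence $\FIID(\Gamma,A)$ is complete under Borel reductions. By a theorem of Kechris \cite{Kechris97}, an analytic set with this property is also complete under continuous reductions.
\end{proof}

Corollary~\ref{cor} follows, since no coanalytic set equals $\FIID(\Gamma,A)$.

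\section{Examples}\label{sec:egs}
We finish with a few kinds of criteria to which Corollary~\ref{cor} applies. Let $\Gamma$ be one of the groups with Cayley graph $T_d$ from the Introduction, and let $|A|\geq48$. Coanalytic sets are closed under countable unions and intersections, so any countable combination of these criteria is also excluded.

\subsection{Entropy formulae}
Let $S_p$ be the random subset of $\Gamma\setminus\{1\}$ that contains each element independently with probability $p$. The percolative entropy of \cite{AP} is
\[H_{perc}(\mu)=\int_0^1\EE\,H_\mu(\sigma_1\,|\,\sigma_{S_p})\,dp,\]
where $\sigma$ has law $\mu$. It is a decreasing limit of continuous functions of $\mu$, and so is the $f$-invariant. Sofic entropy is a Borel function of $\mu$ and the sofic approximation jointly.

Consider any Borel relations among these quantities, required to hold for all finite-valued factors and self-joinings of $\mu$ and for all sofic approximations. Such a requirement is coanalytic, so it cannot characterize the factors of i.i.d. This includes completely positive entropy, and it includes the validity of the percolative formula over every locally tree-like sequence of graphs.

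\subsection{Spatial mixing}
Fix a sequence of pairs of subsets of $\Gamma$, and ask that the conditional law on the first, given the configuration on the second, be close to its unconditional law. Closeness may be measured in total variation or in a transportation metric, on average or in the worst case, and at any prescribed rate. All these conditions are Borel. They include tail triviality, spatial mixing of the conditional distributions of $\mu$, and the direct analogues of the very weak Bernoulli property. So none of them is both necessary and sufficient.

\subsection{Approximation in $\overline d$}
Let $\overline d(\mu,\nu)$ be the least probability of disagreement at the identity among invariant couplings of $\mu$ and $\nu$. This function is lower semicontinuous, and $\FIID(\Gamma,A)$ is separable for it. So the $\overline d$-closure of $\FIID(\Gamma,A)$ is Borel. Consequently there is a single $A$-valued process which is a $\overline d$-limit of factors of i.i.d., has completely positive entropy for every sofic approximation, and is not a factor of i.i.d. Any countable list of further coanalytic necessary conditions may be added.

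Ornstein's finite determination asks that all measures close to $\mu$ in distribution and in entropy be close to it in $\overline d$. This is a coanalytic condition for every Borel notion of entropy. So no choice of such an entropy extends his characterization to $\Gamma$.

\subsection{Constructing the factor map}
One might hope for a general procedure that takes the law of a process and returns a factor map whenever one exists. Suppose that $\mu\mapsto\psi_\mu$ is any Borel map from $\cM(\Gamma,A)$ to the space of measurable functions $[0,1]^\Gamma\to A$. The set of $\mu$ for which $\psi_\mu$ produces a process of law $\mu$ is then Borel. By Theorem~\ref{main}, the procedure fails for some factor of i.i.d.

\end{document}
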